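\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Free Entropy and Fullness for Non-Tracial States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that variables of finite non-microstates free entropy, with respect to any faithful normal state, generate together with their modular translates a full factor. The only exception is a single variable fixed by the modular group. The type and the $\tau$ invariant of the factor can be read off from the given state. For variables with continuous modular spectrum we obtain a dichotomy: either the algebra has a full type III$_1$ summand, or the variables can be recovered exactly from their free Brownian motion at every time.
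\end{abstract}
\maketitle

\section{Introduction.}

For a trace, $n\ge2$ variables of finite microstates free entropy generate a factor without property $\Gamma$ \cite{V3}. Shlyakhtenko \cite{Sh} carried the microstates-free quantities of \cite{V5} over to arbitrary faithful normal states and proved a factoriality theorem for them. That theorem concerns an infinite family with finite Fisher information, and in the non-tracial case it also needs a uniform bound on right multiplications. He left open whether finitely many variables of finite non-microstates entropy generate a factor with trivial asymptotic center. He also suggested that only very special states can carry finite Fisher information.

For traces, Dabrowski \cite{Da} proved that finite entropy gives a factor, and that finite Fisher information excludes property $\Gamma$. Whether finite entropy excludes it is recorded as open in \cite{DI}. Lee \cite{Lee} treats factoriality in the operator-valued tracial setting. For states, Nelson \cite{Ne} considered eigenoperators of the modular group with finite Fisher information. He proved factoriality, computed the type, and obtained fullness in type III$_\lambda$, $0<\lambda<1$. Kumar and Wirth \cite{KW} give fullness criteria in type III which start from a closable derivation.

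The aim of this paper is to settle the question for every state. Our main result, Theorem \ref{main}, gives the implication
\[
\chi^*_\phi(X_1,\dots,X_n:B)>-\infty\ \Rightarrow\
W^*\big(B,\sigma^\phi_r(X_j):r\in\R,\ j\le n\big)\text{ is a full factor},
\]
except when $n=1$, $B=\C$ and $X_1$ is fixed by $\sigma^\phi$. Nothing is assumed about the modular spectrum, and the $X_j$ need not have conjugate variables. It is enough that the free entropy dimension equal $n$, and no smaller value suffices. Moreover, a sequence $\sigma^\phi_{r_k}$ tends to the identity modulo inner automorphisms only if it tends to the identity. This determines the type and the $\tau$ invariant, and shows in what sense $\phi$ is special. The factoriality theorems of \cite{Sh} follow, with no bounds on norms or on right multiplications.

For variables with continuous modular spectrum there is also a statement at each fixed time (Theorem \ref{recover}). Unless the algebra has a full type III$_1$ summand, the Fisher information along the free Brownian motion takes its largest possible value at \emph{all} times. In that case the entropy dimension is zero, although the algebra may be diffuse.

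The main tool is Theorem \ref{coarse}. At almost every time, the part of the initial algebra which is orthogonal to the perturbed algebra generates a coarse bimodule over the latter. Its starting point is a form of Dabrowski's almost everywhere regularity of conjugate variables \cite{Da2}. We combine it with an averaging argument for continuous spectrum. For point spectrum we use a weighted graph version of the identity in \cite{Da}, Popa's spectral gap principle \cite{Po}, and a dimension count in the manner of \cite{CSh}.

\section{Free Entropy for a Faithful Normal State.}

\subsection{Free Brownian motion on Fock space.}

Let $M$ have separable predual, and let $\phi$ be a faithful normal state on $M$. We write $\xi$, $\Delta$, $J$ and $\sigma_r=\Ad\Delta^{ir}$ for its cyclic vector and modular objects, and $M^\phi$ for its centralizer. Inner products are linear in the second variable, and $\eta y=Jy^*J\eta$. For analytic $y$ put $R_y=J\sigma_{-i/2}(y^*)J$, so that $R_ya\xi=ay\xi$ and $R_y^*=R_{\sigma_{-i}(y^*)}$.

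Fix a $\sigma$-invariant von Neumann subalgebra $B$ and non-zero self-adjoint elements $X_1,\dots,X_n$, and assume that
\[
M=W^*(B,\sigma_r(X_j):r\in\R,\ j\le n).
\]
Let $H_j$ be a copy of the closed span of the vectors $\Delta^{ir}X_j\xi$, and let $H=\bigoplus H_j$. The operators $\Delta$ and $J$ act on $H$, and we set $\bar h=J\Delta^{1/2}h$. Let $\cD\subset H$ consist of the vectors which have compact spectrum for $\log\Delta$ and whose components lie in $M\xi$. For $h\in\cD$ define $X(h)\in M$ by requiring that $X(h)\xi$ be the sum of these components. Then $X(h)^*=X(\bar h)$ and $\sigma_z(X(h))=X(\Delta^{iz}h)$. Let $\cA$ be the algebra generated by $X(\cD)$ and the analytic elements of $B$.

Smoothing the $X_j$ along $\sigma$ shows that $\cD$ is dense in $H$ and that $\cA$ is weakly dense in $M$. Ces\`aro averaging shows that $\cD$ contains all eigenvectors of $\Delta$ in $H$. Let $H_c$ be their orthogonal complement. The eigenoperators of $\sigma$ generate an invariant subalgebra of $M$. Subtracting from $X_j$ its expectation onto this subalgebra leaves an element $X_j^c\in M$, the \emph{continuous part} of $X_j$. Smoothing the $X_j^c$ shows that $\cD\cap H_c$ is dense in $H_c$.

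Let $\tilde M$ be the free product of $M$ and the free Araki--Woods algebra of $H$. We keep the letters $\phi,\xi,\Delta,J,\sigma$ for the free product state. By \cite{Sh97,Sh99},
\[
L^2(\tilde M)=\bigoplus_{m\ge0}L^2(M)\otimes(H\otimes L^2(M))^{\otimes m}.
\]
Here $M$ acts on the first leg, $\Delta^{ir}$ acts on all legs, and $J$ conjugates the legs and reverses their order. Put $\ell(h)\eta=\xi\otimes h\otimes\eta$ and $\ell'(h)\eta=\eta\otimes h\otimes\xi$. The semicircular variables are $s(h)=\ell(h)+\ell(\bar h)^*$, and we identify $h$ with $s(h)\xi=\xi\otimes h\otimes\xi$. Let $S_j$ be the semicircular variable given by the copy of $X_j\xi$ in $H_j$. Thus the $S_j$ are free, and $S_j$ has the covariance of $X_j$.

For $\epsilon>0$ we always write $t=\sqrt\epsilon$, and set
\[
X_j^\epsilon=X_j+tS_j,\qquad Y(h)=X(h)+ts(h),
\]
\[
N=N_\epsilon=W^*(B,\sigma_r(X_j^\epsilon):r\in\R,\ j\le n)=W^*(B,Y(\cD)).
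\]
Let $E=E_\epsilon$ be the $\phi$-preserving expectation onto $N$, and $e=e_\epsilon$ the projection onto $L^2(N)$. Since $Y(h)\to X(h)$ in norm, $e_\epsilon\to1$ strongly on $L^2(M)$ as $\epsilon\to0$.

\subsection{Entropy and entropy dimension.}

Put
\[
I(\epsilon)=\sum_j\frac{\|E_\epsilon(S_j)\|_2^2}{\|S_j\|_2^2}\in[0,n].
\]
By the Wick formula, the conjugate variable of $X_j^\epsilon$ in the sense of \cite{Sh}, relative to $B$ and the other variables, is $(1+\epsilon)t^{-1}E(S_j)$; compare \cite[Corollary 3.9]{V5}. In the normalization of \cite{Sh}, therefore,
\[
\Phi_\phi^*(X_1^\epsilon,\dots,X_n^\epsilon:B)=(1+\epsilon)\epsilon^{-1}I(\epsilon).
\]
By \emph{finite entropy}, written $\chi_\phi^*>-\infty$, we mean that this function is integrable near $\epsilon=0$. This condition does not depend on the normalization. Following \cite{CSh}, we define
\[
\delta^\star_\phi(X_1,\dots,X_n:B)=n-\liminf_{\epsilon\to0}I(\epsilon).
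\]
Finite entropy implies $\delta^\star_\phi=n$. So does finite Fisher information. Indeed, the conjugate variable of $X_j$ does not change when the free variables $s(h)$ are added to $B$ \cite[Theorem 3.2]{Sh}, and so its projection onto $L^2(N)$ is $t^{-1}E(S_j)$.

\subsection{Creation operators.}

The annihilation operators serve as a dual system in the sense of \cite{V5}. Part (c) below is an operator form of an estimate in \cite{Da}. Let $P$ be the projection onto $\C\xi$.

\begin{lem}\label{fock}
Let $h,h'\in\cD$.

(a) $\ell(h)$ commutes with $JMJ$, and $[\ell(h)^*,R_{Y(h')}]=t\langle h,h'\rangle P$.

(b) For $\rho\in JNJ$ we have $[\ell(h)^*,\rho]=e[\ell(h)^*,\rho]e$. For $x\in M$ we have $\ell(h)^*xL^2(N)\subset L^2(N)$.

(c) Put $c(h)=e\ell(h)=e\ell(h)e$, viewed on $L^2(N)$. Then $c(h)+c(\bar h)^*=E(s(h))$. There is $a(h)\in N_+$ such that
\[
c(h)^*c(h)\le a(h),\quad c(h)c(h)^*\le a(h),\quad \phi(a(h))=\|eh\|^2+4\|e\bar h\|^2.
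\]
\end{lem}

\begin{proof}
We have $R_{s(h')}=\ell'(h')+\ell'(\Delta\bar h')^*$ and $[\ell(h)^*,\ell'(h')]=\langle h,h'\rangle P$. Also $\ell(h)^*$ commutes with $JMJ$ and with the adjoints of the operators $\ell'(\cdot)$. This gives (a).

Let $y$ be a polynomial in $Y(\cD)$ and analytic elements of $B$. By (a), $[\ell(h)^*,R_y]$ is a sum of terms $R_{y'}PR_{y''}$, with $y',y''$ of the same kind. The first claim of (b) follows by weak continuity. Since $\ell(h)^*x\xi=0$, we get $\ell(h)^*x\rho\xi=[\ell(h)^*,\rho]x\xi\in L^2(N)$, which proves the second.

The first identity in (c) is the compression of $s(h)=\ell(h)+\ell(\bar h)^*$. The commutators of $c(h)$ and $c(h)^*$ with $R_{Y(h')}$ are multiples of $P$, and $c(h)^*P=0$. Hence $c(h)^*c(h)$ commutes with $JNJ$, and so lies in $N$. Its state is $\|c(h)\xi\|^2=\|eh\|^2$. Since $c(h)^*=E(s(\bar h))-c(\bar h)$, we may take
\[
a(h)=c(h)^*c(h)+2|E(s(\bar h))|^2+2c(\bar h)^*c(\bar h).\qedhere
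\]
\end{proof}

\section{The Bimodule Generated by the Initial Algebra.}

\subsection{Changing the time.}

\begin{lem}\label{time}
Let $\zeta\in L^2(M)$ and $h\in\cD$. The functions $f(\epsilon)=\|e_\epsilon\zeta\|^2$ and $\epsilon^{-1}\|e_\epsilon h\|^2$ are non-increasing. If $f$ is differentiable at $\epsilon$, then for all finite families $a_l\in N$ and $\eta_l\in L^2(N)$,
\begin{equation}\label{hs}
\Big|\sum_l\langle(1-e)\zeta,a_l\ell(h)\eta_l\rangle\Big|^2
\le\epsilon|f'(\epsilon)|\,\|h\|^2\Big\|\sum_l a_l\xi\otimes\eta_l\Big\|^2.
\end{equation}
\end{lem}

\begin{proof}
Let $s^\perp$ be a copy of the family $s$, free from $\tilde M$. For $0<\delta<\epsilon$ and $\theta=\delta/\epsilon$ put
\[
s'=\sqrt{1-\theta}\,s-\sqrt\theta\,s^\perp,\qquad s''=\sqrt\theta\,s+\sqrt{1-\theta}\,s^\perp.
\]
Then $M,s',s''$ are free, and $ts=\sqrt{\epsilon-\delta}\,s'+\sqrt\delta\,s''$. The algebra $N'=W^*(B,X+\sqrt{\epsilon-\delta}\,s')$ is a copy of $N_{\epsilon-\delta}$, and $N\subset Q=N'\vee W^*(s'')$. By freeness, the expectations onto $Q$ and onto $N'$ agree on $W^*(M,s')$. Applied to $s'(h)$, this gives $\sqrt{1-\theta}\,\|e_\epsilon h\|\le\|e_{\epsilon-\delta}h\|$. Applied to $\zeta$, it gives
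\[
\|e_Q\zeta-e\zeta\|^2=f(\epsilon-\delta)-f(\epsilon),
\]
where $e_Q$ projects onto $L^2(Q)$. Both functions are therefore non-increasing.

It suffices to prove \eqref{hs} for $\eta_l=b_l\xi$ with $b_l\in N$. The vector $v_\delta=\sum a_ls''(h)b_l\xi$ lies in $L^2(Q)$, so
\[
|\langle(1-e)\zeta,v_\delta\rangle|^2\le(f(\epsilon-\delta)-f(\epsilon))\|v_\delta\|^2.
\]
The $s^\perp$ part of $v_\delta$ is orthogonal to $L^2(\tilde M)$, and $\ell(\bar h)^*$ preserves $L^2(N)$. So the left side is $\theta$ times the left side of \eqref{hs}. As $\delta\to0$, we have
\[
\|v_\delta\|\to\Big\|\sum a_ls^\perp(h)b_l\xi\Big\|=\|h\|\,\Big\|\sum a_l\xi\otimes b_l\xi\Big\|.
\]
Divide by $\theta$ and let $\delta\to0$.
\end{proof}

\subsection{Coarseness.}

Let $\cC_\epsilon$ be the closed $N$-$N$ bimodule generated by $(1-e)L^2(M)$. Call $\epsilon$ \emph{regular} if $\cC_\epsilon$ embeds in a multiple of the coarse bimodule $L^2(N)\otimes L^2(N)$.

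\begin{thm}\label{coarse}
Almost every $\epsilon>0$ is regular.
\end{thm}

\begin{proof}
Choose a countable set $\cA_0\subset\cA$ with $\cA_0\xi$ dense in $L^2(M)$. For almost every $\epsilon$, inequality \eqref{hs} holds with a finite constant for all $\zeta\in\cA_0\xi$ and $h\in\cD$. Fix such $\epsilon$ and $\zeta$. Then $\zeta=\rho\xi$ with $\rho\in JMJ$, and
\[
\zeta^\perp:=(1-e)\zeta=(\rho-\rho_0)\xi,\qquad \rho_0=JE(J\rho J)J.
\]

We first show that, for $w\in M$, $a\in N$ and $\eta\in L^2(N)$,
\begin{equation}\label{replace}
\langle\zeta^\perp,aw\ell(h)\eta\rangle=\langle\zeta^\perp,aE(w)\ell(h)\eta\rangle.
\end{equation}
Put $v=(w-E(w))^*a^*\xi$. By Lemma \ref{fock}(b), $\ell(h)^*v\in L^2(N)$. Since $ev=0$, the same lemma gives $[\ell(h)^*,\rho_0]v=0$. As $\ell(h)^*$ commutes with $\rho$,
\[
e\ell(h)^*(w-E(w))^*a^*\zeta^\perp=e\ell(h)^*(\rho-\rho_0)v=e(\rho-\rho_0)e\,\ell(h)^*v=0.
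\]
This proves \eqref{replace}.

Call a bilinear form $F$ on $N\times L^2(N)$ \emph{square summable} if $F(a,\eta)=\langle\Theta,a\xi\otimes\eta\rangle$ for some $\Theta\in L^2(N)\otimes L^2(N)$. In that case $F(am,T\eta)$ is also square summable, for analytic $m\in N$ and bounded $T$, because $am\xi=R_ma\xi$. By \eqref{hs}, the form $G_h(a,\eta)=\langle\zeta^\perp,a\ell(h)\eta\rangle$ is square summable.

We claim that $F_w(a,\eta)=\langle\zeta^\perp,aw\eta\rangle$ is square summable for every $w\in\cA$. We have $F_1=0$, and $F_{wb}(a,\eta)=F_w(a,b\eta)$ for $b\in B$. The operator $T=Y(h)-t\ell(\bar h)^*$ preserves $L^2(N)$, and $X(h)=T-t\ell(h)$. So \eqref{replace} gives
\[
F_{wX(h)}(a,\eta)=F_w(a,T\eta)-tG_h(aE(w),\eta).
\]
Since $E(w)$ is analytic, the claim follows by induction on the length of a monomial.

Now take $w\in\cA_0$ with $\zeta=w\xi$. For $a\in N$ and $\rho'\in JNJ$,
\[
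\langle\zeta^\perp,a\rho'\zeta^\perp\rangle=F_w(a,\rho'\xi)=\langle\Theta,a\xi\otimes\rho'\xi\rangle.
\]
This functional is normal on $N\bar\otimes JNJ$. The vectors $\zeta^\perp$ generate $\cC_\epsilon$, so $\cC_\epsilon$ is a normal $N\bar\otimes JNJ$-module. This is the assertion.
\end{proof}

We record two consequences. First, let $\epsilon$ be regular. Letting an operator act on the first leg of the coarse bimodule, and compressing, gives a unital completely positive map $\pi_0:\mathbb B(L^2(N))\to\mathbb B(\cC_\epsilon)$. It extends the left action of $N$, and its range commutes with the right action. Averaging $\Delta^{-ir}\pi_0(\Delta^{ir}\cdot\Delta^{-ir})\Delta^{ir}$ with an invariant mean on $\R$ keeps these properties and makes $\pi_0$ equivariant. We put
\begin{equation}\label{pi}
\pi=\id\oplus\,\pi_0:\ \mathbb B(L^2(N))\to\mathbb B(L^2(N)\oplus\cC_\epsilon).
\end{equation}
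This is an $N$-bimodule map, and $L^2(M)\subset L^2(N)\oplus\cC_\epsilon$.

Second, suppose that $\delta^\star_\phi=n$. By Lemma \ref{time}, $I(\epsilon')\le2I(\epsilon)$ for $\epsilon'\in[\epsilon,2\epsilon]$. The translates of the vectors $S_j\xi$ span $H$, and $e$ commutes with $\Delta^{ir}$. Hence there are regular $\epsilon_k\to0$ such that
\begin{equation}\label{small}
\|e_{\epsilon_k}h\|\to0\qquad\text{for all }h\in H.
\end{equation}

\section{Continuous Spectrum.}

\subsection{Asymptotically inner sequences.}

Call a sequence $(z_k,r_k)$ in $M\times\R$ \emph{asymptotically inner} if $(z_k)$ is bounded and
\[
\|z_k\Delta^{ir_k}\eta-\eta z_k\|\to0\qquad\text{for all }\eta\in L^2(M).
\]
For unitaries this is equivalent to $\Ad z_k\circ\sigma_{r_k}\to\id$ in $\operatorname{Aut}(M)$ \cite{Ha}. Put $\zeta_k=z_k\xi$. Taking $\eta=\xi$ and $\eta=x\xi$, with $x$ analytic, we obtain
\begin{equation}\label{central}
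\zeta_k-\xi z_k\to0,\qquad x\zeta_k-R_{\sigma_{r_k}(x)}\zeta_k\to0.
\end{equation}
Since $\xi z_k=\Delta^{1/2}\zeta_k$, also $\Delta^{ir}\zeta_k-\zeta_k\to0$ for each $r$.

We use two facts from \cite{Co}. A factor with separable predual is full if and only if $|\phi(u_k)|\to1$ for all unitaries $u_k$ with $\Ad u_k\to\id$. A full factor is never of type III$_0$. We also use that an algebra other than $\C$ which has a faithful normal state with trivial centralizer is a factor of type III$_1$ \cite{Lo}.

\begin{lem}\label{diffuse}
If $B$ is diffuse, it contains unitaries $b_l\to0$ weakly with $\|b_l\xi-\xi b_l\|\to0$.
\end{lem}

\begin{proof}
Write $1=p_0+\sum p$, where $p_0B^\phi p_0$ is diffuse or zero and the $p$ are minimal projections of $B^\phi$. It suffices to find such unitaries in each corner. For $p_0$ take them in $p_0B^\phi p_0$. Each $pBp$ is diffuse and has trivial centralizer, so it is a III$_1$ factor. By \cite{CSt}, it has a faithful normal state with diffuse centralizer, and the unitary conjugates of that state are norm dense in the normal states. Take conjugates which converge to the normalized restriction of $\phi$, and take high powers of Haar unitaries in their centralizers. The Powers--St\o rmer inequality gives the required estimate.
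\end{proof}

\subsection{An orthogonality relation.}

\begin{prop}\label{orth}
Let $\epsilon$ be regular and $h\in\cD$. Assume that $h\in H_c$ or that $B$ is diffuse. Let $(z_k,r_k)$ be asymptotically inner, and put $h_k=\Delta^{ir_k}h$. Then
\[
\langle(1-e)h,\ hz_kz_k^*-z_kh_kz_k^*\rangle\to0.
\]
\end{prop}

\begin{proof}
We take limits along an arbitrary free ultrafilter. With $\pi$ as in \eqref{pi}, define a positive functional on $\mathbb B(L^2(\tilde M))$ by
\[
\omega(T)=\lim\langle\zeta_k,\pi(eTe)\zeta_k\rangle.
\]
It is invariant under $\Ad\Delta^{ir}$. We claim that
\begin{equation}\label{kill}
\omega(Q)=0\qquad\text{for }Q=x\ell(h)\ell(h)^*x^*,\quad x\in M.
\end{equation}
The operator $Q$ vanishes on $L^2(M)$. On the complement $(L^2(M)\otimes H)\otimes L^2(\tilde M)$ it equals $|v\rangle\langle v|\otimes1$, where $v=x\xi\otimes h$. It suffices to find weakly null vectors $v_l$ of norm $\|v\|$ with $\omega(|v_l\rangle\langle v_l|\otimes1)\to\omega(Q)$. Indeed, averages of $|v_l\rangle\langle v_l|$ over suitable finite sets of large indices then have arbitrarily small norm.

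If $h\in H_c$, Wiener's theorem provides such vectors among the $\Delta^{ir}v$. If $B$ is diffuse, take $v_l=b_l^*x\xi\otimes h$, with $b_l$ as in Lemma \ref{diffuse}. For a unitary $b\in B$, the vector $b\zeta_k$ is asymptotic to $z_k\Delta^{ir_k}(b\xi)$, while $\zeta_k\sigma_{r_k}(b)=z_k\Delta^{ir_k}(\xi b)$. Since $\pi(eQe)$ commutes with the right action of $B$,
\[
|\omega(b^*Qb)-\omega(Q)|\le2\sup_k\|z_k\|^2\,\|Q\|\,\|b\xi-\xi b\|.
\]
This proves \eqref{kill}. The same argument applies to $\bar h$.

Put $D=\pi(c(h)^*)$. The Kadison--Schwarz inequality and \eqref{kill} give $D\zeta_k\to0$ and $\pi(c(\bar h)^*)\zeta_k\to0$. By Lemma \ref{fock}(c) and \eqref{central},
\[
D^*\zeta_k=E(s(h))\zeta_k+o(1)=(eh)z_k+o(1).
\]
By \eqref{central} we also have
\[
\theta_k:=Y(h)\zeta_k-R_{Y(h_k)}\zeta_k=t(hz_k-z_kh_k)+o(1).
\]
Consequently
\begin{equation}\label{first}
\langle D^*\zeta_k,\theta_k\rangle=t\langle eh,(hz_k-z_kh_k)z_k^*\rangle+o(1).
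\end{equation}

We compute the left side in another way. Since
\[
\ell(h)^*Y(h)=t\|h\|^2+\ell(h)^*X(h)+t\ell(h)^*\ell(\bar h)^*,
\]
the Cauchy--Schwarz inequality and \eqref{kill} give
\[
\lim\langle\zeta_k,DY(h)\zeta_k\rangle=t\|h\|^2\omega(1).
\]
Next, $[D,R_{Y(h_k)}]=t\langle h,h_k\rangle P$, by Lemma \ref{fock}(a) on $L^2(N)$ and by the choice of $\pi_0$ on $\cC_\epsilon$. Since $D\zeta_k\to0$, we get
\begin{align*}
\langle D^*\zeta_k,\theta_k\rangle
&=t\|h\|^2\|\zeta_k\|^2-t\langle h,h_k\rangle|\phi(z_k)|^2+o(1)\\
&=t\langle h,(hz_k-z_kh_k)z_k^*\rangle+o(1).
\end{align*}
Now subtract \eqref{first}.
\end{proof}

\subsection{Exact recovery.}

\begin{thm}\label{recover}
(a) If no direct summand of $M$ is a full factor of type III$_1$, then $X_j^c\in N_\epsilon$ for all $j$ and all $\epsilon>0$.

(b) If $B$ is diffuse and no direct summand of $M$ is a full factor, then $X_j\in N_\epsilon$ for all $j$ and all $\epsilon>0$.
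\end{thm}

\begin{proof}
Let $\epsilon$ be regular. Let $h\in\cD\cap H_c$ in case (a), and $h\in\cD$ in case (b). Write $1$ as a sum of central projections $p$, such that each $Mp$ is a factor or has diffuse center. For each $p$ we find an asymptotically inner sequence such that $z_kz_k^*\to\kappa p$ weakly, with $\kappa>0$, and such that $z_k$ or $h_k$ tends weakly to zero.

If $Mp$ has diffuse center, take $r_k=0$ and weakly null unitaries of that center.

If $Mp$ is a factor which is not full, take unitaries $u_k\in Mp$ with $\Ad u_k\to\id$ and with weak limit $\gamma p$, where $|\gamma|<1$. Put $z_k=u_k-\gamma p$ and $r_k=0$.

In the remaining case we are in (a), and $Mp$ is semifinite or of type III$_\lambda$ with $0<\lambda<1$. Then $\sigma_T=\Ad u^*$ on $Mp$, for some $T>0$ and some unitary $u\in Mp$. The spectral measure of $h$ for $\Delta^{iT}$ has no atoms, so $\Delta^{im_kT}h\to0$ weakly for some integers $m_k$. Put $z_k=u^{m_k}$ and $r_k=m_kT$.

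In every case $z_kh_kz_k^*=z_k\xi\otimes h_k\otimes\xi z_k^*$ tends weakly to zero. Proposition \ref{orth} gives $\langle(1-e)h,hp\rangle=0$, and summing over $p$ gives $eh=h$. Thus $s(h)\in N$, and so $X(h)\in N$. The theorem follows for regular $\epsilon$. It follows for all $\epsilon$ because $\|e_\epsilon\zeta\|$ is non-increasing for $\zeta\in L^2(M)$.
\end{proof}

Suppose that $X_j=X_j^c$ for all $j$. The theorem then says that the inequality $I(\epsilon)<n$, at one single time, produces a full III$_1$ summand. In particular, $\delta^\star_\phi=0$ when $M$ is injective or semifinite. The exception in (a) is needed, since for free quasi-free semicircular variables $I(\epsilon)=n\epsilon/(1+\epsilon)$.

\section{Point Spectrum.}

In this section $\delta^\star_\phi=n$, and $\epsilon_k=t_k^2$ are regular times satisfying \eqref{small}. We assume that one of the following holds:
\begin{enumerate}
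\item[(I)] $\Delta$ has an eigenvalue $\lambda\ne1$ on $H$;
\item[(II)] $n\ge2$ and $X_1,X_2\in M^\phi$;
\item[(III)] $X_1\in M^\phi$ and $B^\phi\ne\C$.
\end{enumerate}

\subsection{A weighted graph.}

In each case we choose a matrix algebra $F$ with a faithful state $\psi$, and a finite graph. A vertex $v$ carries a projection $p_v\in F\otimes B$. An oriented edge $\alpha$, going from $\alpha^-$ to $\alpha^+$, carries $f_\alpha\in F$ and $h_\alpha\in\cD$. The reverse edge $\bar\alpha$ carries $f_\alpha^*$ and $\bar h_\alpha$. We put $\hat\phi=\psi\otimes\phi$ and $\mu_v=\hat\phi(p_v)$.

In case (I) we may assume that $\lambda<1$. Let $F=M_3(\C)$, and let $\psi$ have diagonal density with entries proportional to $1,\lambda,\lambda^2$. The graph is the path with vertices $0,1,2$, and the $p_v$ and $f_\alpha$ are the corresponding matrix units. For $\alpha=(v,v+1)$, let $h_\alpha$ be a multiple of a fixed $\lambda$-eigenvector, with $\|h_\alpha\|^2=\mu_v$. Then $\|\bar h_\alpha\|^2=\lambda\mu_v=\mu_{v+1}$.

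In the other two cases $F=\C$ and $f_\alpha=1$. In case (II) there is one vertex with two self-reverse loops, carrying the normalized vectors $S_1\xi$ and $S_2\xi$. In case (III), $p_0$ and $p_1=1-p_0$ are non-zero projections of $B^\phi$. The edges are the four pairs $(v,v')$, and each carries the normalized vector $S_1\xi$.

Put
\[
x_\alpha=p_{\alpha^-}(f_\alpha\otimes X(h_\alpha))p_{\alpha^+},
\]
and define $s_\alpha$, $y_\alpha$, $\ell_\alpha$ in the same way from $s$, $Y$, $\ell$. The $p_v,x_\alpha,s_\alpha,y_\alpha$ lie in the centralizer of $\hat\phi$ on $F\otimes\tilde M$. We write $\tau$ for the trace $\hat\phi$ on this centralizer. For $g$ in it,
\begin{equation}\label{edge}
\langle h_\alpha,h_\beta\rangle\,p_{\alpha^+}f_\alpha^*\,(\id\otimes\phi)(p_{\alpha^-}gp_{\beta^-})\,f_\beta p_{\beta^+}
=\delta_{\alpha\beta}\,\tau(p_{\alpha^-}g)\,p_{\alpha^+}.
\end{equation}
In case (I) this holds because $(\id\otimes\phi)(g)$ is diagonal, and edges of opposite directions carry orthogonal vectors. In the other cases it is immediate. If $g\in F\otimes M$, the left side of \eqref{edge} is $E_{F\otimes M}(s_\alpha^*gs_\beta)$.

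\subsection{Spectral gap.}

By a \emph{hyperstate} we mean a state $\omega$ on $\mathbb B(L^2(M))$ which extends $\phi$ and satisfies $\omega(Tx)=\omega(\sigma_i(x)T)$ for all $x\in\cA$. See \cite{KW} for the relation of this condition to amenability.

\begin{lem}\label{nohyper}
There is no hyperstate.
\end{lem}

\begin{proof}
Fix $\epsilon$, and let $\cP$ be the von Neumann algebra generated by the $p_v$ and $y_\alpha$. By Lemma \ref{fock}(a) and \eqref{edge}, $\ell_\alpha^*$ restricts to an operator $d_\alpha$ on $L^2(\cP)$. For a path monomial $w=y_{\alpha_1}\cdots y_{\alpha_m}$ from $v$ to $v'$, it is given by
\[
d_\alpha w=t\sum_{l:\ \alpha_l=\alpha}\tau(w_{\le l-1})\,w_{>l}.
\]
Here $w=w_{\le l}w_{>l}$ is the splitting after $l$ letters, with $w_{\le0}=p_v$ and $w_{>m}=p_{v'}$. Using the trace property,
\[
\sum_\alpha[d_\alpha,y_\alpha]w=t\sum_{\alpha^+=v}\mu_{\alpha^-}w
+t\sum_{l=1}^m\big(\tau(w_{\le l})w_{>l}-\tau(w_{\le l-1})w_{>l-1}\big).
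\]
The last sum telescopes to $\tau(w)p_{v'}-\mu_vw$. Thus
\begin{equation}\label{tele}
\sum_\alpha[d_\alpha,y_\alpha]=tg+t\sum_v|p_v\rangle\langle p_v|\ge tg,\qquad
g=\sum_\alpha\mu_{\alpha^-}p_{\alpha^+}-\sum_v\mu_vp_v.
\end{equation}

In cases (II) and (III) put $q=1$. Then $\tau(qg)$ equals $1$ and $2\mu_0\mu_1$ respectively. In case (I), let $q$ be the sum of $p_1$, $p_2$ and the range projection of $y_{(0,1)}$. Then $q$ is central in $\cP$ and $\tau(qp_0)\le\mu_1$, so
\[
\tau(qg)\ge(\mu_1-\mu_0)\mu_1+(\mu_0+\mu_2-\mu_1)\mu_1+(\mu_1-\mu_2)\mu_2\ge\mu_2^2.
\]
In all cases $\tau(qg)\ge\kappa$, with $\kappa>0$ independent of $\epsilon$.

Suppose that $\omega$ is a hyperstate. Extend it to $\mathbb B(L^2(\tilde M))$ by compressing to $L^2(M)$, and put $\hat\omega=\psi\otimes\omega$. This state extends $\hat\phi$ on $F\otimes\tilde M$, and it has the $x_\alpha$ in its centralizer. By Arveson's theorem, the inclusion of $\cP$ extends to a completely positive map
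\[
\Psi:\mathbb B(L^2(\cP))\to F\otimes\mathbb B(L^2(\tilde M)),
\]
which is a $\cP$-bimodule map. Put $D_\alpha=\Psi(qd_\alpha q)$. By \eqref{tele},
\[
t\kappa\le\sum_\alpha\hat\omega([D_\alpha,y_\alpha])=t\sum_\alpha\hat\omega([D_\alpha,s_\alpha]).
\]
By Lemma \ref{fock}(c), $d_\alpha^*d_\alpha$ and $d_\alpha d_\alpha^*$ are bounded above by corners of $E_\cP(1\otimes a(h_\alpha))$. Hence $\hat\omega(D_\alpha^*D_\alpha)$ and $\hat\omega(D_\alpha D_\alpha^*)$ are at most $\phi(a(h_\alpha))$. It follows that
\[
\kappa\le2\sum_\alpha\|s_\alpha\|\,\phi(a(h_\alpha))^{1/2}.
\]
By \eqref{small} the right side tends to zero along $\epsilon_k$, which is a contradiction.
\end{proof}

\begin{lem}\label{gap}
Suppose that $M$ is a factor. If $(u_k,r_k)$ is asymptotically inner and the $u_k$ are unitary, then $\|(1-e_{\epsilon_k})u_k\xi\|\to0$.
\end{lem}

\begin{proof}
Write $e_k,E_k,\pi_k$ for $e,E,\pi_0$ at time $\epsilon_k$, and put $\eta_k=(1-e_k)u_k\xi\in\cC_{\epsilon_k}$. Along a free ultrafilter, define
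\[
\omega(T)=\lim\langle\eta_k,\pi_k(e_kTe_k)\eta_k\rangle,\qquad T\in\mathbb B(L^2(\tilde M)).
\]
For $x\in M_+$, the element $E_k(x)$ commutes with $e_k$. So \eqref{central} gives
\[
\omega(x)\le\lim\langle\xi u_k,E_k(x)\xi u_k\rangle=\phi(x).
\]

Let $x=X(h)$, and let $x_k=Y(h)$ at time $\epsilon_k$. Alternatively, let $x=x_k$ be an analytic element of $B$. By \eqref{central}, $x_k\eta_k-R_{\sigma_{r_k}(x_k)}\eta_k\to0$. The same holds for $\sigma_{-i}(x_k^*)$, so
\[
\sigma_i(x_k)^*\eta_k-R_{\sigma_{r_k}(x_k)}^*\eta_k\to0.
\]
The range of $\pi_k$ commutes with the right action, and therefore $\omega(Tx)=\omega(\sigma_i(x)T)$. This relation extends to $x\in\cA$.

On $M$ we have $\omega(x)=\langle\xi,x\rho\xi\rangle$ for some $\rho\in M'$. The relation just proved gives $[\rho,R_x]\xi=0$ for $x\in\cA$. Thus $\rho$ is central, hence scalar. Let $\mathbb B(L^2(M))$ act on the first leg of the Fock space. If $\omega(1)>0$, then $\omega/\omega(1)$ is a hyperstate on it. So $\omega(1)=0$ by Lemma \ref{nohyper}.
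\end{proof}

\subsection{Cycles.}

Let $\cP_0$ be generated by the $p_v$ and $x_\alpha$. Give $L^2(\cP_0)\otimes L^2(\cP_0)$ its outer bimodule structure. A \emph{cycle} is a family $c=(c_\alpha)$ in this space with
\[
c_\alpha=p_{\alpha^-}c_\alpha p_{\alpha^+},\qquad\sum_\alpha[x_\alpha^*,c_\alpha]=0.
\]
The cycles form a module for the inner action $a\otimes b\mapsto aa'\otimes b'b$. Let $(v_1,v_2)$ be $(2,2)$ in case (I) and $(0,1)$ in case (III). In case (II), let both be the unique vertex.

\begin{lem}\label{cycles}
Let $z,z'$ be central projections of $\cP_0$ with $zp_{v_1}\ne0$ and $z'p_{v_2}\ne0$. Then there is a non-zero cycle with $c_\alpha=zc_\alpha z'$ for all $\alpha$.
\end{lem}

\begin{proof}
Put $\nu_v=\tau(zp_v)$ and $\nu'_v=\tau(z'p_v)$. The map $c\mapsto\sum[x_\alpha^*,c_\alpha]$ commutes with the inner action and takes values in $\bigoplus_vp_v(L^2(\cP_0)\otimes L^2(\cP_0))p_v$. So the cycles in question have von Neumann dimension at least
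\[
d=\sum_\alpha\nu_{\alpha^-}\nu'_{\alpha^+}-\sum_v\nu_v\nu'_v.
\]
In case (II), $d=\tau(z)\tau(z')>0$. In case (III), $d=\nu_0\nu_1'+\nu_1\nu_0'>0$.

In case (I) we first show that $x=X(h)$ is injective, where $h$ is the $\lambda$-eigenvector. The argument is related to the absence of zero divisors in \cite{CS}. Let $f,f'\in M^\phi$ be the kernel projections of $x$ and $x^*$. The polar part of $x$ is an eigenoperator, so $\phi(1-f')=\lambda\phi(1-f)$ and $f'\ne0$. From $exf\xi=0$ we get $Y(h)ef\xi=tc(h)ef\xi$. Since $f'Y(h)=tf's(h)$ and $ef\xi=\xi E(f)$,
\[
\|f's(h)ef\xi\|\le\|c(h)(\xi E(f))\|\le\phi(a(h))^{1/2}.
\]
Passing to the limit along $\epsilon_k$ gives $\phi(f')\phi(f)\|h\|^2=0$. Thus $f=0$.

The sum of $p_1$, $p_2$ and the range projection of $x_{(0,1)}$ is central in $\cP_0$, and we may cut $z$ and $z'$ by it. Injectivity then gives $\nu_0=\nu_1\ge\nu_2$, and likewise for $\nu'$. Hence
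\[
d=\nu_1\nu_2'+\nu_2\nu_1'-\nu_2\nu_2'\ge\nu_2\nu_2'>0.\qedhere
\]
\end{proof}

\begin{prop}\label{point}
$M$ is a factor. If $(u_k,r_k)$ is asymptotically inner and the $u_k$ are unitary, then $|\phi(u_k)|\to1$.
\end{prop}

\begin{proof}
We first prove the second claim when $M$ is a factor, or when $u_k$ is a fixed central unitary and $r_k=0$. In both situations $(1-e_{\epsilon_k})u_k\xi\to0$, and this remains true if $(u_k,r_k)$ is replaced by a subsequence while the $\epsilon_k$ are kept. It suffices to show that $|\phi(u)|=1$ when $u_k\to u$ weakly.

Let $\varrho$ be the density of $\psi$, and let $\hat\xi$ be the cyclic vector of $\hat\phi$. Put $\hat u_k=\varrho^{-ir_k}\otimes u_k$ and $\zeta_k=\hat u_k\hat\xi$. By \eqref{central}, the vectors $\zeta_k-\hat\xi\hat u_k$, $[p_v,\zeta_k]$ and $[x_\alpha,\zeta_k]$ tend to zero. After passing to a subsequence, we may assume that $\|[x_\alpha,\zeta_k]\|=o(t_k)$ and that $\hat u_k\to\hat u$ weakly. Then $\hat u$ lies in the centralizer and commutes with $\cP_0$. So $u_0=E_{\cP_0}(\hat u)$ is a central contraction in $\cP_0$.

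Work at time $\epsilon_k$, and put $\hat e=1\otimes e$ and $m_k=\hat e\zeta_k$. Thus $m_k-\zeta_k\to0$, and
\[
[y_\alpha,m_k]=\hat e[x_\alpha,\zeta_k]+t_k\,\hat e(s_\alpha\zeta_k-\zeta_ks_\alpha).
\]
We have $\hat es_\alpha\zeta_k=p_{\alpha^-}(f_\alpha\otimes c(h_\alpha))p_{\alpha^+}m_k$, and $m_k=\hat\xi\,(\id\otimes E)(\hat u_k)+o(1)$. By Lemma \ref{fock}(c),
\[
\|\hat es_\alpha\zeta_k\|\le\phi(a(h_\alpha))^{1/2}+o(1)\to0.
\]
The same estimate applies to $J\zeta_k=\hat\xi\hat u_k^*$, and gives $\hat e(\zeta_ks_\alpha)\to0$. Hence $[y_\alpha,m_k]=o(t_k)$, that is,
\begin{equation}\label{inner}
t_k^{-1}[x_\alpha,m_k]+[s_\alpha,\zeta_k]\to0.
\end{equation}

Fix an edge $\beta$. By \eqref{edge}, the formula $\iota_k(a\otimes b)=as_\beta\hat u_kb\hat\xi$ defines a $\cP_0$-bimodular contraction on $L^2(\cP_0)\otimes L^2(\cP_0)$. For a cycle $c$ we therefore have $\sum_\alpha\langle[x_\alpha,m_k],\iota_kc_\alpha\rangle=0$ exactly. By \eqref{inner},
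\[
\sum_\alpha\langle[s_\alpha,\zeta_k],\iota_kc_\alpha\rangle\to0.
\]
The map $g\mapsto E_{F\otimes M}(s_\alpha^*gs_\beta)$ is normal and of finite rank on $F\otimes M$. Using this and \eqref{edge}, we find
\begin{align*}
\langle s_\alpha\zeta_k,\iota_k(a\otimes b)\rangle&\to\delta_{\alpha\beta}\,\tau(p_{\beta^-}a)\,\tau(p_{\beta^+}b),\\
\langle\zeta_ks_\alpha,\iota_k(a\otimes b)\rangle&\to\delta_{\alpha\beta}\,\tau(p_{\beta^-}u_0^*a)\,\tau(p_{\beta^+}u_0b).
\end{align*}
It follows that $\langle1\otimes1,c_\beta-u_0^*c_\beta u_0\rangle=0$. The cycles are invariant under the inner action, so $u_0^*c_\beta u_0=c_\beta$ for every cycle $c$ and every $\beta$.

Let $\gamma_1$ and $\gamma_2$ be spectral values of $u_0$ in the corners $p_{v_1}$ and $p_{v_2}$. Apply Lemma \ref{cycles} to the spectral projections of $u_0$ for small discs around them. This gives $\bar\gamma_1\gamma_2=1$. As $\|u_0\|\le1$, we conclude that $u_0$ is a scalar of modulus one on $p=p_{v_1}\vee p_{v_2}$. In case (I) $p=p_2$, and otherwise $p=1$. So $\tau(p)=|\hat\phi(\hat up)|=\tau(p)|\phi(u)|$, and $|\phi(u)|=1$.

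Applied to central unitaries, this shows that $M$ is a factor. The second claim now holds in general.
\end{proof}

\section{Factoriality and Fullness.}

\subsection{Finite families.}

\begin{thm}\label{main}
Let $M$ have separable predual, and let $\phi$ be a faithful normal state on $M$. Suppose that $M$ is generated by a $\sigma^\phi$-invariant subalgebra $B$ and the modular translates of non-zero self-adjoint elements $X_1,\dots,X_n$. Assume that $n\ge2$, or $B\ne\C$, or $X_1\notin M^\phi$. Assume further that
\[
\delta^\star_\phi(X_1,\dots,X_n:B)=n,
\]
as is the case if the free entropy is finite. Then:

(a) $M$ is a full factor.

(b) $\sigma^\phi_{r_k}\to\id$ in $\operatorname{Out}(M)$ if and only if $\sigma^\phi_{r_k}\to\id$ in $\operatorname{Aut}(M)$.

(c) $M$ is of type II$_1$ if $\sigma^\phi$ is trivial. It is of type III$_\lambda$, $0<\lambda<1$, if $\sigma^\phi$ has least period $2\pi/|\log\lambda|$. Otherwise it is of type III$_1$.
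\end{thm}

\begin{proof}
We claim that $|\phi(u_k)|\to1$ whenever the $u_k$ are unitaries with $\Ad u_k\circ\sigma_{r_k}\to\id$.

Suppose first that $H_c\ne0$ or that $B$ is diffuse. Choose a unit vector $h$ to which Proposition \ref{orth} applies, and put $h_k=\Delta^{ir_k}h$. For each regular $\epsilon$, that proposition gives
\[
\limsup_k\big|1-|\phi(u_k)|^2\langle h,h_k\rangle\big|\le2\|e_\epsilon h\|.
\]
The claim follows from \eqref{small}.

Suppose now that $H_c=0$ and that $B$ is not diffuse. If (I) fails, all $X_j$ lie in $M^\phi$. If (II) also fails, then $n=1$ and $B\ne\C$. As $B$ is not a III$_1$ factor, $B^\phi\ne\C$, and (III) holds. So the claim follows from Proposition \ref{point}.

For constant central $u_k$, the claim shows that $M$ is a factor. For $r_k=0$ it shows that $M$ is full. If $\sigma_{r_k}\to\id$ in $\operatorname{Out}(M)$, choose unitaries $u_k$ with $\Ad u_k\circ\sigma_{r_k}\to\id$. By the claim, $u_k-\phi(u_k)\to0$ $*$-strongly. Hence $\Ad u_k\to\id$, and (b) follows.

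By (b), $\sigma_r$ is inner only if it is trivial. So Connes' invariant $T(M)$ is the kernel of $\sigma$. The factor $M$ is infinite-dimensional. This is clear if $H_c\ne0$ or $B$ is diffuse, and otherwise it follows from Lemma \ref{nohyper}, since a matrix algebra has a hyperstate. As a full factor is not of type III$_0$, the group $T(M)$ determines the type as stated in (c).
\end{proof}

For $B=\C$, part (b) identifies the $\tau$ invariant of \cite{Co}. It is the weakest group topology on $\R$ which makes the covariances $r\mapsto\phi(X_j\sigma^\phi_r(X_j))$ continuous. Part (b) also restricts the states which admit generators of finite entropy.

\begin{cor}
Under the hypotheses of Theorem \ref{main}, let $\psi$ be any faithful normal state on $M$. Then $\sigma^\psi_{r_k}\to\id$ implies $\sigma^\phi_{r_k}\to\id$. If $\psi$ is almost periodic, so is $\phi$, and the eigenvalues of $\Delta_\phi$ lie in the group $\Lambda$ generated by those of $\Delta_\psi$. If $M$ is semifinite, $\phi$ is a trace.
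\end{cor}

\begin{proof}
The two modular groups agree in $\operatorname{Out}(M)$, so (b) gives the first claim. If $\psi$ is almost periodic, it follows that $r\mapsto\Delta_\phi^{ir}$ is continuous for the topology which $\R$ inherits from the compact dual of $\Lambda$. It therefore extends to that dual, which gives the second claim. The third is contained in (c).
\end{proof}

The value $n$ in Theorem \ref{main} cannot be lowered. Let $M_0$ be generated by $n$ free quasi-free semicircular variables $X_j$, free from one another together with their translates. Put $M=M_0\oplus\C$, and give the unit $p$ of $M_0$ the weight $\kappa<1$. The Wick formula gives $E(pS_jp)=\kappa^2tE(X_j)$, while $\|S_j-pS_jp\|_2^2=(1-\kappa^2)\|S_j\|_2^2$. Thus $\delta_\phi^\star\ge n\kappa^2$, which is as close to $n$ as we please, and $M$ is not a factor.

If $M$ is already known to be a factor, a smaller dimension may force fullness. For variables with continuous spectrum, Theorem \ref{recover} shows that any positive value does. We have not determined the corresponding threshold for point spectrum.

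\subsection{Infinite families.}

Finally, we recover Theorems 4.4 and 4.5 of \cite{Sh} under weaker hypotheses.

\begin{cor}
Let $\phi$ be a faithful normal state on any von Neumann algebra $M$. Let $B_1\subset B_2\subset\cdots$ be $\sigma^\phi$-invariant subalgebras whose union has weak closure containing the center of $M$. Suppose that for each $j$ there is a non-zero $X=X^*\in M$ with $\delta^\star_\phi(X:B_j)=1$. Then $M$ is a factor.
\end{cor}

\begin{proof}
Let $z$ be central, and suppose that $E_{B_j}(z)$ is not a scalar. This element is fixed by $\sigma^\phi$, so it generates an invariant subalgebra $B\ne\C$ with separable predual. Since $I(\epsilon)$ decreases when $B_j$ is replaced by $B$, we have $\delta^\star_\phi(X:B)=1$. By Theorem \ref{main}, $Q=W^*(B,\sigma^\phi_r(X):r\in\R)$ is a factor. Hence $E_Q(z)$ is a scalar, and so is $E_B(z)=E_{B_j}(z)$, a contradiction. Thus $z=\lim E_{B_j}(z)$ is a scalar.
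\end{proof}

Here fullness can fail. Put $B_1=\C$ and $B_{j+1}=(B_j*W^*(X_j))\otimes M_2(\C)$, with traces and with $X_j$ standard semicircular. Then $\Phi^*(X_j:B_j)=1$ for all $j$, but the successive copies of $M_2(\C)$ give non-trivial central sequences in the inductive limit.

\end{document}
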